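\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\def\IR{{\mathbb R}}
\def\IS{{\mathbb S}}
\def\IZ{{\mathbb Z}}
\def\id{{\rm id}}
\def\diam{{\rm diam}\,}
\title{Distortion and unique continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove unique continuation for the Beltrami system in dimension $n\geq 3$ when the coefficients are only bounded and measurable. Two solutions coincide if they agree on a set of positive measure, or if they have contact of infinite order at a point where one of them is locally injective. This follows from a doubling inequality for mappings whose iterates are uniformly quasiconformal wherever they are defined. That inequality in turn rests on a rigidity theorem: a uniformly quasiconformal local flow of $\IR^n$ extends to a flow of the sphere. Both statements fail in the plane. The main step adapts a surgery of Kl\'en and Martin, which discards a mapping on well separated islands. Here the islands are thin tubes about the trajectories that run off to infinity.
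\end{abstract}

\section{Introduction}

In the plane, a quasiconformal change of variables makes the solutions of a Beltrami equation holomorphic, so each is determined by its values on any open set. In higher dimensions the Beltrami system is overdetermined and there is no such change of variables. Iwaniec and Martin showed that its solutions may even branch \cite{IM}; the general theory is described in \cite{IMbook,Msurvey}. The unique continuation problem asks whether solutions are still determined by their values on an open set.

For smooth coefficients this is classical. For measurable coefficients the closest result is Martin's solution of the Hilbert--Smith conjecture for quasiconformal actions \cite{M}. With Newman's theorem, it shows that a solution which maps a domain homeomorphically {\em onto itself}, preserves the structure and fixes an open set is the identity. In that case the iterates form a group. In general orbits leave the domain, and to our knowledge the problem has remained open.

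We solve it by discarding the orbits that leave. Kl\'en and Martin \cite{KM} showed that on a family of islands which are separated in modulus, a planar mapping can be replaced using only its values on the surrounding rings, at a cost which does not depend on what was removed. We use this idea, rather than their theorem, on tubes in $\IR^n$. The ring about a tube is connected exactly when $n\geq3$, and this is the only place where the dimension matters.

\section{Germs of conformal mappings}

A {\em conformal structure} on a domain is a bounded measurable field $G$ of positive definite symmetric matrices of determinant one. Given structures $G$ on $\Omega\subset\IR^n$ and $H$ on $\Omega'\subset\IR^n$, the {\em Beltrami system} for a continuous $f\in W^{1,n}_{loc}(\Omega,\Omega')$ with $J_f\geq0$ is
\begin{equation}\label{be}
Df(x)^t\,H(f(x))\,Df(x)=J_f(x)^{2/n}\,G(x),\qquad\mbox{almost every }x\in\Omega .
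\end{equation}

A homeomorphism $\varphi$ between open subsets of $\IR^n$ is a {\em $K$-germ} if every iterate $\varphi^m$, $m\in\IZ$, is $K$-quasiconformal on the open set where it is defined. Suppose that $f$ and $g$ solve (\ref{be}), are injective near $x_0$, and have $f(x_0)=g(x_0)$. By the chain rule $\varphi=g^{-1}\circ f$ preserves $G$ near $x_0$, and so do its iterates. Thus $\varphi$ is a $K$-germ, with $K$ depending only on $n$ and $\|G\|_\infty$.

A {\em $K$-flow} is a continuous local flow $\varphi_t$ on $\IR^n$ such that each $\varphi_t$ is $K$-quasiconformal on its open domain $D_t$. Local flows are taken to be maximal. So if the forward lifetime $\tau(x)$ is finite then $\varphi_t(x)\to\infty$ as $t\to\tau(x)$, and similarly in backward time.

We fix a small number $\eta=\eta(n)\leq1/8$, specified in Lemma \ref{nss}. Let $B$ be a closed ball of radius $r$. The {\em escape time} $T(B)$ of a germ is the least $m\geq1$ such that one of $\varphi^{\pm m}$ either is not defined on $B$ or moves some point of $B$ by more than $\eta r$. If there is no such $m$, then $T(B)=\infty$. For a flow we take the infimum over real $m>0$. We write $T(x,r)$ for $T(\overline B(x,r))$.

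\section{Three problems}

\noindent{\bf Problem 1.} {\em Does every $K$-flow extend to a flow of $K$-quasiconformal homeomorphisms of $\IS^n=\IR^n\cup\{\infty\}$?}

\medskip
This is an analogue for flows of Zorich's global homeomorphism theorem \cite{Zo}.

\medskip
\noindent{\bf Problem 2.} {\em Bound $T(B)$ by a multiple of $T(4B)$ which depends only on $n$ and $K$.}

\medskip
Such a bound says that a germ cannot be very close to the identity on one ball and much further from it on the next.

\medskip
\noindent{\bf Problem 3.} {\em Show that two solutions of (\ref{be}) which agree on an open set agree everywhere.}

\medskip
Theorems \ref{complete}, \ref{doubling} and \ref{uc} solve these for all $n\geq3$, each one leading to the next. Our constants come from compactness and are not explicit. We first record the results that we shall quote.

\subsection{Quasiconformal mappings}
A mapping $f\in W^{1,n}_{loc}$ is $K$-quasiregular if $|Df|^n\leq KJ_f$ almost everywhere, and $K$-quasiconformal if it is also an embedding. For the following see \cite{H,R,V}.

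\begin{itemize}
\item[(Q1)] A $K$-quasiconformal $f:2B\to\IR^n$ is quasisymmetric on $B$. That is, $|f(x)-f(y)|\leq\omega(|x-y|/|x-z|)\,|f(x)-f(z)|$, where $\omega(t)=C\max(t^c,t^{1/c})$ depends only on $n$ and $K$.
\item[(Q2)] A locally bounded family of $K$-quasiconformal mappings is normal, and its nonconstant limits are $K$-quasiconformal.
\item[(Q3)] If $f$ is $K$-quasiconformal and $\Psi$ is smooth, then $\int_E|D(\Psi\circ f)|^n\leq K\int_{f(E)}|D\Psi|^n$.
\item[(Q4)] A quasiregular mapping has a continuous representative, which is constant or else open and discrete. In the second case its branch set is closed, has measure zero, does not separate the domain, and consists of the points with local degree greater than one.
\end{itemize}

\subsection{Transformation groups}
All actions below are continuous, and $q$ is a prime.

\begin{itemize}
\item[(T1)] (Martin \cite{M}) A compact group acting effectively by quasiconformal homeomorphisms on a connected Riemannian manifold is a Lie group.
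\item[(T2)] (Newman \cite{N}, Dress \cite{D}) Let a nontrivial finite group act effectively on a connected manifold. Then its fixed set has empty interior. If the manifold is a bounded domain in $\IR^n$ containing a ball of radius $\rho$, and the action extends to the closure, then some orbit has diameter at least $c_n\rho$, where $c_n>0$.
\item[(T3)] (Smith, see \cite{B}) A finite $q$-group acting on $\IR^n$ has a fixed point.
\item[(T4)] (Borel's formula \cite[Ch.~XIII]{B}) If $A=(\IZ/q)^k$ acts nontrivially on $\IS^n$, then some subgroup of index $q$ fixes a point which $A$ does not fix.
\item[(T5)] (Floyd \cite{F}) A torus acting on $\IS^n$ has only finitely many isotropy groups.
\end{itemize}

\section{Small subgroups}

Escape times are used here as in the work of Gleason and Yamabe on Hilbert's fifth problem.

\begin{lemma}\label{nss}
For each $\theta>0$ there is $N(\theta)$, depending also on $n$ and $K$, with the following property. If $B$ has radius $r$ and $N(\theta)|m|<T(B)$, then $|\varphi^m-\id|\leq\theta r$ on $\frac12B$. The same holds for $K$-flows, with $m$ real.
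\end{lemma}
\noindent{\bf Proof.} Take $B$ to be the unit ball. If the lemma fails, (Q2) gives $K$-quasiconformal mappings $g_i$ of the interior of $B$, $i\in\IZ$, all within $\eta$ of the identity, such that $g_ig_j=g_{i+j}$ on $\frac34B$ and $g_1\neq\id$ on $\frac12B$. The closure of this family acts as a nontrivial compact group on the domain swept out by the images of $B(0,\frac34)$. By (T1) this is a Lie group, so it has a nontrivial finite subgroup. All orbits have diameter at most $2\eta$. This contradicts (T2) once we choose $\eta<3c_n/8$. \hfill$\Box$

\begin{lemma}\label{global}
There is an integer $A=A(n,K)$ with the following property. Let $g$ be a homeomorphism of $\IS^n$ all of whose iterates are $K$-quasiconformal. If $|g^i-\id|\leq\eta$ on $\overline B(0,1)$ for $|i|\leq A$, then $|g-\id|\leq\eta$ on $\overline B(0,4)$.
\end{lemma}
\noindent{\bf Proof.} Otherwise a subsequence of counterexamples converges to some $g\neq\id$ which satisfies the hypothesis for every $i$. By Lemma \ref{nss}, $g$ fixes $B(0,\frac12)$ pointwise. Its iterates are therefore equicontinuous on $\IS^n$, and their closure is a nontrivial compact group fixing an open set. This contradicts (T1) and (T2). \hfill$\Box$

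\medskip
The next lemma says that a rotation cannot slow down at infinity.

\begin{lemma}\label{torus}
Let $\psi_t$ be a $K$-flow, defined for all time, with $\{\psi_t\}$ locally uniformly bounded. Suppose that for each $p>0$,
\begin{equation}\label{slow}
\sup\{|\psi_t(x)-x|:\ |x|\leq R,\ |t|\leq p\}=o(R)\qquad\mbox{as }R\to\infty .
\end{equation}
Then $\psi_t=\id$ for all $t$.
\end{lemma}
\noindent{\bf Proof.} By (Q2) and (T1) the closure of $\{\psi_t\}$ is a torus. Suppose it has dimension $k\geq1$. By (T5) there is $p$ such that the flow goes round every one-dimensional orbit of the torus within time $p$. There is also a prime $q$ which does not divide the number of components of any isotropy group. Let $E\cong(\IZ/q)^k$ be the $q$-torsion subgroup.

A homeomorphism of finite order cannot map a ball over a neighbourhood of its closure. So by (Q1), if $g\in E$ and $|g(y)-y|\leq r$, then $g(B(y,r))\subset B(y,Cr)$. Hence whenever we rescale about $y$ by a length at least $\diam Ey$, the rescaled actions subconverge to an action of $E$ on $\IR^n$. The same is true for any subgroup $E'$.

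Put $\sigma(y)=\diam E'y$. We claim that $E'$ has a fixed point within $C\sigma(y)$ of $y$. First, if $\sigma(y)>0$ there is $y'$ with $|y'-y|\leq C\sigma(y)$ and $\sigma(y')\leq\sigma(y)/2$. For otherwise, rescaling by $\sigma(y)$ would give a limit action without fixed points, contrary to (T3). Repeating this step proves the claim.

Now rescale about $0$ by $R\to\infty$. The limit action of $E$ is nontrivial, since otherwise Lemma \ref{nss} and (T2) would show that $E$ acts trivially. By (T4) and the claim, there are a subgroup $E'$ of index $q$ and, for a sequence $R\to\infty$, points $z_R$ fixed by $E'$ with $|z_R|\leq CR$ and $\diam Ez_R\geq cR$. By the choice of $q$, the isotropy group of $z_R$ has dimension at least $k-1$. So the orbit of $z_R$ is a circle of diameter at least $cR$, which the flow traverses within time $p$. This contradicts (\ref{slow}). \hfill$\Box$

\section{Trajectories and tubes}\label{tubes}

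Fix a $K$-flow and a point $x_0$ which it does not fix. In this section and the next, constants may depend on the flow and on $x_0$, and $\approx$ denotes comparability. All points are close enough to $x_0$, and all times and radii are small enough. Trajectories need not be rectifiable, as Tukia's groups \cite{Tu} show, so we measure distance by time. Put
\[
\delta(x,t)=\max_{|s|\leq t}|\varphi_s(x)-x|,\qquad h(x,r)=\min\{t:\delta(x,t)=r\},\qquad d(x,y)=h(x,|x-y|).
\]

\subsection{A flow box}

\begin{lemma}\label{box}
There are $\alpha,\beta>0$ such that
\begin{equation}\label{gauge}
cR^{\alpha}\leq\frac{h(x,Rr)}{h(x,r)}\leq CR^{\beta}\quad(R\geq1),\qquad h(y,r)\approx h(x,r)\quad(|x-y|\leq r).
\end{equation}
Moreover $d(x,y)\approx d(y,x)$, $d(x,z)\leq C(d(x,y)+d(y,z))$, and
\begin{equation}\label{dflow}
d(\varphi_s(x),\varphi_s(y))\approx d(x,y),\qquad d(x,\varphi_s(x))\approx|s| .
\end{equation}
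\end{lemma}
\noindent{\bf Proof.} Choose a ball $O$ about $x_0$ and $t_1>0$ such that, for $|s|\leq3t_1$, the map $\varphi_s$ is defined on $2O$ and keeps the points near $x_0$ in $O$. For such points the trajectory has diameter at least $c>0$ over each of $[-t_1,0]$ and $[0,t_1]$.

\smallskip
{\em Step 1.} Let $a_j$ be the diameter of the trajectory of $x$ over $[jt,(j+1)t]$. Suppose that $a_0/a_1$ is very small. Applying (Q1) to $\varphi_{jt}$ gives $a_j\leq a_{j+1}/2$ for all $|j|t\leq2t_1$. Then the trajectory over $[-t_1,0]$ has diameter at most $a_0$, which is false for small $t$. The forward trajectory shows in the same way that $a_1/a_0$ is not very small. So adjacent arcs of equal duration have comparable diameters, and
\[ \delta(x,2t)\leq C\delta(x,t). \]
This gives the lower bound in (\ref{gauge}). Comparing $y$ with a point of the trajectory at distance $\delta(x,t)$ from $x$, we also get from (Q1) that
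\begin{equation}\label{nonexp}
|\varphi_s(y)-\varphi_s(x)|\leq C\,\omega\big(|y-x|/\delta(x,t)\big)\,\delta(x,t),\qquad |s|\leq t,\ y\in O .
\end{equation}

{\em Step 2.} We show that $h(x,r)\leq CT(x,r)$ for $r\leq r_0$. Suppose instead that $h(x_j,r_j)/T(x_j,r_j)\to\infty$. Replace $r_j$ by a radius $r\in[r_j,r_0]$ at which $T(x_j,r)r^{-\alpha/2}$ is within a factor two of its infimum. By Step 1 the ratio $h/T$ still tends to infinity, and so $r_j\to0$. In addition we now have
\[ T(x_j,Rr_j)\geq\tfrac12R^{\alpha/2}\,T(x_j,r_j),\qquad 1\leq R\leq r_0/r_j . \]
Rescale space about $x_j$ by $r_j$, and time by $T(x_j,r_j)$. By Lemma \ref{nss} and (Q2) a subsequence converges to a $K$-flow. This flow is nontrivial, because it moves a point of the closed unit ball by $\eta$ at time $1$ or $-1$. By (\ref{nonexp}), with $t=h(x_j,r_j)$, it is defined for all time and locally uniformly bounded. By the last display and Lemma \ref{nss} it satisfies (\ref{slow}). This contradicts Lemma \ref{torus}.

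\smallskip
{\em Step 3.} By Step 2 and Lemma \ref{nss}, for $|s|\leq h(x,4r)/C$ the map $\varphi_s$ moves the points of $B(x,2r)$ by less than $r$. Thus $h(y,r)\geq h(x,4r)/C$ when $|x-y|\leq r$. This completes (\ref{gauge}). The approximate symmetry and triangle inequality for $d$ follow at once.

Let $t=d(x,y)$, so that $|x-y|=\delta(x,t)$. By (Q1), $|\varphi_s(x)-\varphi_s(y)|\leq C\delta(\varphi_s(x),t)$. Hence $d(\varphi_s(x),\varphi_s(y))\leq Ct$. Using $\varphi_{-s}$ as well gives the first part of (\ref{dflow}).

For the second part put $r=\delta(x,|s|)$. Since $h(x,r)\leq|s|<h(x,2r)$, we have $h(x,r)\approx|s|$. So it is enough to show that $|\varphi_s(x)-x|\geq cr$. By (\ref{nonexp}) there is $C'$ such that $\varphi_u(\overline B(x,r))\subset B(x,C'r)$ for $|u|\leq|s|$. By (\ref{gauge}) there is a fixed integer $J$ with $\delta(x,J|s|)>C'r$. Suppose that $|\varphi_s(x)-x|\leq\theta r$. Then (\ref{nonexp}), with $t=J|s|$, gives
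\[ |\varphi_{(j+1)s}(x)-\varphi_{js}(x)|\leq C_J\,\omega(\theta)\,r,\qquad |j|\leq J . \]
If $JC_J\omega(\theta)\leq1$, all the points $\varphi_{js}(x)$ with $|j|\leq J$ lie in $\overline B(x,r)$. Then $\delta(x,J|s|)\leq C'r$, a contradiction. \hfill$\Box$

\subsection{Tubes}
Fix a small time $t_2$, and then a much smaller closed cube $Q_0$ centred at $x_0$. For $x,y\in Q_0$ consider
\[ \inf\{d(\varphi_s(x),y):|s|\leq t_2\} . \]
By (\ref{dflow}) only times $|s|\leq t_2/2$ matter. So this quantity is again symmetric and satisfies the triangle inequality, both up to constants. A suitable power of it, with exponent $a>0$, is therefore comparable to a pseudometric $\varrho$ on $Q_0$ \cite[Proposition 14.5]{H}. We call the closed $\varrho$-balls {\em tubes}.

For a cube $Q\subset Q_0$ with centre $x_Q$ and side $\ell$, put $\lambda(Q)=h(x_Q,\ell)^a$. The $\varrho$-diameter of $3Q\cap Q_0$ is at most $C\lambda(Q)$. Given an integer $L$, we divide $Q_0$ into $L^n$ equal {\em children}, divide these again, and so on. By (\ref{gauge}), $\lambda$ decreases geometrically, up to a constant factor, along each nested sequence of cubes.

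\begin{lemma}\label{grid}
Let $n\geq3$. There are $L$ and $\epsilon>0$ with the following property. To each cube $Q$ and each tube $Z$ of radius at most $\epsilon\lambda(Q)$ we can assign a nonempty family ${\cal C}(Q,Z)$ of children of $Q$, all disjoint from $Z$, such that:
\begin{itemize}
\item[(i)] ${\cal C}(Q,Z)$ is connected through common faces;
\item[(ii)] if $Q$ and $Q'$ have a common face, then so do some members of ${\cal C}(Q,Z)$ and ${\cal C}(Q',Z')$.
\end{itemize}
Moreover there is $\gamma>0$ such that every tube of radius $r$ has volume at most $Cr^\gamma$.
\end{lemma}
\noindent{\bf Proof.} If $Z$ misses $Q$, take all the children. Otherwise rescale $Q$ to unit size, and let $\Gamma$ be the trajectory of the centre of $Z$ for $|s|\leq t_2$. By Lemma \ref{box}, $Z\cap Q$ lies in a neighbourhood of $\Gamma\cap3Q$ whose width tends to $0$ with $\epsilon$. The same lemma shows that $\Gamma\cap3Q$ lies in an arc which is bi-H\"older, with uniform constants, when parametrised by rescaled time. Such arcs form a compact family.

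Since $n\geq3$, two arcs cannot cover a face of the cube, and one arc cannot separate the cube \cite{HW}. By compactness there are $\sigma_0>\sigma_1>0$ with two properties. First, every face contains a point further than $\sigma_0$ from any two given arcs of the family. Second, given one arc, all points of the cube further than $\sigma_0$ from it lie in a single component $W$ of the set of points of the cube further than $\sigma_1$ from it.

Choose $L$ so that the children have diameter less than $\sigma_1/4$. Choose $\epsilon$ so that $Z\cap Q$ lies within $\sigma_1/2$ of the arc. The children which meet $W$ then have the required properties.

Finally, a tube of radius $r$ misses a child of every cube with $\epsilon\lambda(Q)\geq r$. By (\ref{gauge}) this applies to all cubes of the first $c\log(1/r)-C$ generations, which gives the volume bound. \hfill$\Box$

\section{Separation of tubes}

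We now remove the tubes on which a given measure concentrates, as in Cartan's lemma. The ring about each of these tubes will contain only much smaller ones. This takes the place of the separation in modulus of \cite{KM}, and the surgery is done by averaging over the cubes that remain.

An {\em edge} is a pair of cubes of the same generation with a common face. We identify it with the union of the two cubes.

\begin{theorem}\label{surgery}
Let $n\geq3$. There is a constant $C$ with the following property. Let $\nu$ be a finite Borel measure on $(Q_0,\varrho)$, let $\kappa>0$ with $\|\nu\|/\kappa$ small enough, and let $m\geq1$. Then we can {\em keep} certain cubes of generations $0,\ldots,m$, so that $Q_0$ is kept, the parent of a kept cube is kept, and each kept cube of generation less than $m$ has a kept child. If $P$ is the union of the kept cubes of generation $m$, the following hold.
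\begin{itemize}
\item[(a)] $|Q_0\setminus P|\leq C\|\nu\|/\kappa$. For fixed $k\leq m$, all cubes of generation $k$ are kept if $\|\nu\|/\kappa$ is less than a constant depending on $k$.
\item[(b)] Let $w$ be a vector valued $W^{1,n}$ function near $P$ with $\int_{P\cap S}|Dw|^n\leq\nu(S)$ for all $\varrho$-Borel sets $S$. For a kept cube $Q$ of generation $m$, let $w_Q$ be the mean of $w$ on $Q$. For any other kept cube, let $w_Q$ be the mean of the values at its kept children. Then
\[ |w_Q-w_{Q_0}|\leq C\kappa^{1/n}\quad\mbox{for all kept $Q$},\qquad\sum|w_Q-w_{Q'}|^n\leq C\|\nu\| , \]
where the sum is over the edges of kept cubes in any one generation.
\end{itemize}
\end{theorem}
\noindent{\bf Proof.} Choose $c_1>0$ so that $\epsilon\lambda(R)\geq c_1\lambda(Q)$ whenever $R$ is a child of $Q$. Choose $M\geq3$ so that if a tube $B$ has radius at least $c_1\lambda(Q)/3$, and $3B$ meets $Q$, then $3Q\cap Q_0\subset MB$. A further constant $C_0$ appears in Step 3, depending only on the choices made so far. Take $b\in(0,\gamma]$ so small that
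\[ \theta:=(3M)^b-1\leq\min\Big(\frac14,\frac1{2C_0}\Big),\qquad (c_1/\epsilon)^b>\frac12 . \]

{\em Step 1: the tubes.} Let $r(y)$ be the largest $r\geq 0$ for which the tube of centre $y$ and radius $r$ has mass at least $\kappa r^b$. By the basic covering theorem \cite[Theorem 1.2]{H} there are disjoint tubes $B_i$, with centres $y_i$ and radii $r_i=r(y_i)>0$, such that each $y$ with $r(y)>0$ lies in some $3B_i$ with $r_i\geq r(y)/2$. We have $\sum\kappa r_i^b\leq\|\nu\|$.

If $j\neq i$, $r_j\leq r_i$ and $MB_j$ meets $MB_i$, then $B_j\subset3MB_i\setminus B_i$. By the maximality of $r_i$ this ring has mass at most $\theta\kappa r_i^b$. Summing over all such $j$ gives the separation property
\begin{equation}\label{sep}
\sum_j r_j^b\leq\theta\,r_i^b .
\end{equation}

{\em Step 2: the cubes.} We arrange that every kept cube $Q$ satisfies
\begin{equation}\label{free}
3r_i<\epsilon\lambda(Q)\quad\mbox{whenever $3B_i$ meets $Q$.}
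\end{equation}
This holds for $Q_0$ when $\|\nu\|/\kappa$ is small. Let $Q$ be kept. Call $i$ {\em active} for $Q$ if $3B_i$ meets $Q$ and $3r_i\geq c_1\lambda(Q)$. By (\ref{sep}), (\ref{free}) and the choice of $b$, at most one index is active. If there is none, keep all the children of $Q$. If $i$ is active, keep the family ${\cal C}(Q,3B_i)$ and call $Q$ {\em perforated}. In both cases the kept children satisfy (\ref{free}).

Every discarded cube lies in some $MB_i$. So Lemma \ref{grid} gives
\[ |Q_0\setminus P|\leq C\sum r_i^\gamma\leq C\|\nu\|/\kappa . \]
Also, no index is active in the first $k$ generations if all the $r_i$ are small. This proves (a).

\smallskip
{\em Step 3: averaging.} From now on edges consist of kept cubes. For $E=\{Q,Q'\}$ put $e(E)=|w_Q-w_{Q'}|^n$. In generation $m$, the Poincar\'e inequality gives $e(E)\leq C\int_E|Dw|^n$. In earlier generations we claim that
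\[ e(E)\leq\sum_F c(F,E)\,e(F), \]
where $F$ runs over the edges of the next generation inside $E$, and the coefficients are as follows.

Suppose that neither $Q$ nor $Q'$ is perforated. Then $w_{Q'}-w_Q$ is the mean of $L^n$ telescoping sums, each with $L$ terms. By Jensen's inequality each occurrence of $F$ receives the weight $L^{n-1}L^{-n}=1/L$. A given $F$ occurs at most $L$ times among all such $E$, so these coefficients add up to at most $1$. If $Q$ or $Q'$ is perforated, their kept children are connected through faces by Lemma \ref{grid}. We may then take $c(F,E)$ to be a constant depending on $L$ and $n$.

Let ${\cal E}$ be a set of edges of one generation, with union $X$. Let $I$ be the set of indices which are active for some kept cube in $X$, and let $v(x)$ be the number of $i\in I$ with $x\in MB_i$. Iterate the inequality above down to generation $m$. The total weight of an edge $F$ of generation $m$ can grow only in those generations where $F$ lies in an edge with a perforated cube, and then only by a bounded factor. In such a generation $F\subset MB_i$, where $i$ is the active index. Since $r_i$ is comparable to the size $\lambda$ of that cube, each $i$ occurs in a bounded number of generations. Hence there is $C_0$, independent of $b$, such that
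\[ \sum_{E\in{\cal E}}e(E)\leq C\int_S(1+C_0)^{v(x)}\,d\nu(x) \]
for any tube $S$ containing $X$ and all the $MB_i$, $i\in I$.

Expand the integrand as a sum over subsets of $I$, and order each subset by decreasing radius. We have $\nu(MB_i)\leq2\kappa r_i^b$. So by (\ref{sep}) the subsets with $l\geq1$ elements contribute at most
\[ 2C_0^l\,\theta^{l-1}\sum_{i\in I}\kappa r_i^b\leq2C_0\,2^{1-l}\,\nu(S). \]
Therefore
\begin{equation}\label{energy}
\sum_{E\in{\cal E}}e(E)\leq C\nu(S).
\end{equation}

{\em Step 4.} Taking all the edges of a generation in (\ref{energy}) gives the second estimate in (b). For the first, take the edges between the kept children of a kept cube $Q$, and choose $y\in Q$. We may take for $S$ the tube of centre $y$ and radius $C\lambda(Q)$. By (\ref{free}) and Step 1 this radius exceeds $r(y)$, so $\nu(S)\leq C\kappa\lambda(Q)^b$. The kept children are connected, so each of them, say $R$, has
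\[ |w_R-w_Q|\leq C\kappa^{1/n}\lambda(Q)^{b/n} . \]
Summing over the ancestors of a cube completes the proof. \hfill$\Box$

\section{Solutions}

\subsection{Problem 1}

\begin{theorem}\label{complete}
If $n\geq3$, every $K$-flow extends to a flow of $K$-quasiconformal homeomorphisms of $\IS^n$.
\end{theorem}
\noindent{\bf Proof.} If all trajectories exist for all time, we simply fix $\infty$. Otherwise, reversing time if necessary, choose $x_0$ with $t_0=\tau(x_0)<\infty$. The points $\varphi_{-s}(x_0)$, for small $s>0$, lie in $D_{t_0}$.

Take $t_2<t_0$ and $Q_0$ as in Section \ref{tubes}, with $Q_0$ so small that $Q_0\subset D_{t_0-t_2}$ and that some ball in $D_{t_0}$ misses $Q_0$. Choose a closed ball $B_*\subset Q_0\cap D_{t_0}$. Let $\pi:\IR^n\to\IR^{n+1}$ be the inverse of stereographic projection onto the unit sphere.

\smallskip
{\em Step 1: most trajectories survive.} Let $\zeta>0$. A point has zero $n$-capacity, so there is a smooth $u:\IR^n\to[0,1]$ such that $\int|\nabla u|^n\leq\zeta^n$ and $u=1$ outside some ball $B(0,\rho)$. We can also make $u$ vanish on the trajectories of $Q_0$ up to time $t_0-t_2$, and on those of $B_*$ up to time $t_0$. Put $\Psi=(u,\zeta\pi)$. For a $\varrho$-Borel set $S$ define
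\[ \nu(S)=K\int_{X(S)}|D\Psi|^n,\qquad X(S)=\{\varphi_t(x):\ x\in S,\ t_0-t_2\leq t\leq t_0,\ t<\tau(x)\}. \]
If $\varphi_t(x)=\varphi_{t'}(x')$ for two such pairs, then $\varrho(x,x')=0$. So $\nu$ is a measure, and $\|\nu\|\leq C\zeta^n$. Fix $\kappa$, independently of $\zeta$, so that the bound $C\kappa^{1/n}$ in Theorem \ref{surgery} is at most $1/8$.

Consider the pairs $(t,x)\in[0,t_0]\times Q_0$ for which the trajectory of $x$ stays in $\overline B(0,\rho)$ up to time $t$. They form a compact subset of the domain of the flow. So for all large $m$, if $(t,x)$ is such a pair, then $u\circ\varphi_t$ is defined and has oscillation at most $1/8$ on each cube of generation $m$ containing $x$. Let $P$ be given by Theorem \ref{surgery} for such an $m$. When $\zeta$ is small, $P$ meets $B_*$ by part (a).

We claim that $P\subset D_{t_0}$. If not, there is a first time $t\leq t_0$ at which $u\circ\varphi_t$ reaches $3/4$ on $P$. At that time $P\subset D_t$ and $t>t_0-t_2$. By (Q3), part (b) applies to $w=\Psi\circ\varphi_t$. Hence the means of $u\circ\varphi_t$ on any two cubes of $P$ differ by at most $1/4$. Since $u\circ\varphi_t=0$ on $B_*$, we get
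\[ u\circ\varphi_t\leq\tfrac18+\tfrac14+\tfrac18<\tfrac34\quad\mbox{on }P. \]
This is a contradiction. Letting $\zeta\to0$, we see from (a) that $D_{t_0}$ has full measure in $Q_0$.

\smallskip
{\em Step 2: the remaining trajectories are removable.} Put $F=\pi\circ\varphi_{t_0}$ and apply (b) to $w=\zeta F$. Fix a generation $k$. For small $\zeta$ and large $m$, all its cubes are kept and
\begin{equation}\label{disc}
\sum|F_Q-F_{Q'}|^n\leq C\zeta^{-n}\|\nu\|\leq C,
\end{equation}
where the sum is over all its edges. Here $F_Q$ is a weighted mean of $F$ over $P\cap Q$, in which each cube of generation $m$ has at least its Lebesgue weight. Since $|F|=1$, it differs from the ordinary mean over $Q$ by at most $2|Q\setminus P|/|Q|$.

Letting $\zeta\to0$, we find that (\ref{disc}) holds for the ordinary means, with $C$ independent of $k$. So the step functions formed from these means have difference quotients bounded in $L^n$. They converge to $F$ in $L^1$, and therefore $F\in W^{1,n}$ on the interior of $Q_0$.

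Since $\varphi_{t_0}$ is injective, it omits a ball on $Q_0\cap D_{t_0}$. After a M\"obius transformation it is therefore a bounded $W^{1,n}$ mapping which satisfies the distortion inequality almost everywhere. By (Q4) it extends to an open quasiregular mapping $\Theta$ from the interior of $Q_0$ to $\IS^n$. An open mapping which is injective on a dense open set is injective, so $\Theta$ is quasiconformal. Also $\Theta(x_0)=\lim_{s\to0^+}\varphi_{t_0-s}(x_0)=\infty$.

\smallskip
{\em Step 3: the extension.} Near $\infty$, for small $s$, define $\Phi_s=\Theta\circ\varphi_s\circ\Theta^{-1}$. By the group law and the density of $D_{t_0}$ in $Q_0$, this agrees with $\varphi_s$ where both are defined. The two formulas give a local flow on the compact manifold $\IS^n$, and hence a flow $\Phi_t$ for all time. Each $\Phi_t$ is a composition of quasiconformal mappings and equals $\varphi_t$ on $D_t$.

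The complement of $D_t$ is an arc of the trajectory through $\infty$. It is covered by finitely many quasiconformal images of the tube of radius zero about $x_0$, and so has measure zero. Therefore $\Phi_t$ is $K$-quasiconformal. \hfill$\Box$

\subsection{Problem 2}

The choice of ball in the next proof is a form of Zalcman's rescaling \cite{Za}.

\begin{theorem}\label{doubling}
Let $n\geq3$ and let $A$ be as in Lemma \ref{global}. There is $\Lambda=\Lambda(n,K)$ such that if $\varphi$ is a $K$-germ and $\varphi^{\pm1}$ are defined on $\Lambda B$, then
\[ T(B)\leq A\,T(4B). \]
\end{theorem}
\noindent{\bf Proof.} Call $B$ {\em bad} if $T(B)>AT(4B)$. Put $N=N(\eta/4)$. By Lemma \ref{nss},
\begin{equation}\label{sub}
T(B')\geq T(B)/N
\end{equation}
whenever $B'\subset\frac12B$ has at least a quarter of the radius of $B$.

Suppose that $B=\overline B(x,r)$ is bad and that $\varphi^{\pm1}$ are defined on $(3R+4)B$. If there is a bad ball $B'=\overline B(y,r/2)$ with $|y-x|\leq Rr$ and $T(4B')<T(4B)$, replace $B$ by $B'$. This can happen only finitely often, because $T(4B)$ is a positive integer. The centre moves by at most $2Rr$ in all.

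Normalise the last ball to be the closed unit ball $B$, and put $T_0=T(4B)$. Then $\varphi^{\pm1}$ are defined on $B(0,R)$. For $|y|\leq R$ we have either $T(y,2)\geq T_0$ or $T(y,2)\geq T(y,\frac12)/A$. By (\ref{sub}), $T(0,\frac12)\geq T_0/N$, and $T(y',\frac12)\geq T(y,2)/N$ when $|y'-y|\leq\frac12$. By induction,
\begin{equation}\label{lower}
T(y,\tfrac12)\geq T_0\,(AN)^{-j-1}\qquad\mbox{for }|y|\leq j/2\leq R .
\end{equation}

If the theorem fails, we obtain such germs $\varphi_k$ with $R_k\to\infty$ and $T_k=T(4B)$. We show that for large $k$ in a subsequence,
\begin{equation}\label{contra}
|\varphi_k^m-\id|\leq2\eta\quad\mbox{on $4B$, for all }|m|\leq T_k .
\end{equation}
This contradicts the definition of $T_k$. Note that $\varphi_k^m$ moves the points of $B$ by at most $\eta$ when $|m|\leq AT_k$.

Suppose first that $T_k=T_0$ is constant. By (Q1) and (Q2) a subsequence converges to a homeomorphism $\varphi$ of $\IR^n$ whose iterates are $K$-quasiconformal. Applying Lemma \ref{global} to $\varphi^m$, $|m|\leq T_0$, gives (\ref{contra}).

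Suppose next that $T_k\to\infty$. By (\ref{lower}) and Lemma \ref{nss}, for each compact set and each $\theta>0$ there is $t>0$ with the following property. For large $k$ and $|m|\leq tT_k$, the map $\varphi_k^m$ is defined on that set and moves its points by at most $\theta$. With (Q2), this shows that a subsequence of $(t,x)\mapsto\varphi_k^{[tT_k]}(x)$ converges locally uniformly near $\{0\}\times\IR^n$. The limit is continuous and obeys the group law, so it generates a maximal local flow $\psi_t$. By subdividing time we see that the convergence is locally uniform on the whole domain of this flow. Hence $\psi_t$ is a $K$-flow.

By Theorem \ref{complete} it extends to $\IS^n$. It moves the points of $B$ by at most $\eta$ for $|t|\leq A$. So by Lemma \ref{global} it moves those of $4B$ by at most $\eta$ for $|t|\leq1$. These trajectories stay in $\IR^n$, and (\ref{contra}) follows. \hfill$\Box$

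\subsection{Problem 3}

\begin{theorem}\label{uc}
Let $n\geq3$, and let $f$ and $g$ solve (\ref{be}) on a domain $\Omega$, with the same bounded measurable structures $G$ and $H$. Suppose that either
\begin{itemize}
\item[(a)] $f=g$ on a set of positive measure, or
\item[(b)] $g$ is injective near $x_0$, and $|f(x)-g(x)|=O(|x-x_0|^k)$ for every $k$.
\end{itemize}
Then $f=g$ on $\Omega$.
\end{theorem}
\noindent{\bf Proof.} In case (a) we may assume by (Q4) that neither map is constant. We then let $x_0$ be a point of density of $\{f=g\}$ outside both branch sets. In case (b), $|g(x)-g(x_0)|\geq c|x-x_0|^C$ by (Q1). So $f$ has local degree one at $x_0$ and is injective nearby. In both cases $\varphi=g^{-1}\circ f$ is a $K$-germ fixing $x_0$.

Suppose that $\varphi$ is not the identity near $x_0$. Then $T(x_0,r)$ is finite for all small $r$ by Lemma \ref{nss}. Theorem \ref{doubling} gives
\begin{equation}\label{poly}
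T(x_0,r/4)\leq A\,T(x_0,r),\qquad\mbox{and so}\qquad T(x_0,r)\leq Cr^{-\log_4A}.
\end{equation}

In case (b), $g^{-1}$ is H\"older continuous. So $\varphi^{\pm1}$ move the points of $B(x_0,2r)$ by $O(r^k)$ for every $k$. Then $T(x_0,r)\geq c_kr^{1-k}$, contrary to (\ref{poly}).

In case (a), each iterate fixes a subset of $B(x_0,r)$ whose density tends to one as $r\to0$. By (Q1) and (Q2), it follows that $T(x_0,r)\geq2$ for small $r$. It also follows that the iterates with $|m|<T(x_0,r)$ move the points of $B(x_0,r/2)$ by at most $\theta r$, where $\theta\to0$ as $r\to0$. Composing up to $J=[\eta/4\theta]$ of these, we obtain $T(x_0,r/4)\geq JT(x_0,r)/2$. This contradicts (\ref{poly}) when $J>2A$.

Thus $f=g$ near $x_0$. Let $\Omega_0$ be the complement in $\Omega$ of the two branch sets. It is dense and connected. Let $x\in\Omega_0$ be a limit of interior points of $\{f=g\}$, and form the germ $\varphi$ at $x$. Then $T(B)=\infty$ for some small ball $B$ as close to $x$ as we wish. By Theorem \ref{doubling}, $T(4^jB)=\infty$ for as long as $\varphi^{\pm1}$ are defined on $4^{j-1}\Lambda B$. So Lemma \ref{nss} shows that $\varphi$ is the identity near $x$. The interior of $\{f=g\}$ is therefore open and closed in $\Omega_0$, and $f=g$ on $\Omega$. \hfill$\Box$

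\section{Examples}

Theorems \ref{complete} and \ref{doubling} fail in the plane, even for $K=1$. The flow of $\dot z=z^3$ has two different trajectories which reach $\infty$ in finite forward time, so it does not extend to the sphere. The germ $z+z^k$ has $T(0,r)$ comparable to $r^{1-k}$, so no one constant $A$ serves for all $k$. By contrast, (\ref{poly}) shows that when $n\geq3$ a $K$-germ which is not the identity near a fixed point has contact with the identity there of order at most $1+\log_4A$. A parabolic M\"obius transformation has contact of order two.

The boundedness of the structure cannot be dropped from Theorem \ref{uc}. Let $v$ be a smooth function which vanishes on $(-\infty,0]$ and is positive elsewhere, and put $\varphi(x)=x+v(x_n)e_1$. On the upper half-space the map $x\mapsto(x_1/v(x_n),x_2,\ldots,x_n)$ conjugates $\varphi$ to a translation. Pull back the Euclidean structure by this map, and use the Euclidean structure on the lower half-space. The resulting unbounded structure is preserved by both $\varphi$ and the identity, and these agree on a half-space.

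\section{Distortion and iteration}

A self mapping of $\IS^n$ is {\em uniformly quasiregular} if its iterates are $K$-quasiregular for a common $K$. Such a mapping preserves a bounded measurable conformal structure \cite{IM}. For a recent use of this structure in the study of Fatou components, see \cite{Fl}.

\begin{corollary}
Let $n\geq3$ and let $f:\IS^n\to\IS^n$ be uniformly quasiregular, nonconstant and not injective. Then the periodic points of $f$ form a set of measure zero. In particular, no iterate of $f$ is the identity on a Fatou component.
\end{corollary}
\noindent{\bf Proof.} The maps $f^m$ and $\id$ solve the same Beltrami system on the domain $\IR^n\setminus f^{-m}(\infty)$, and they are not equal. By Theorem \ref{uc} they agree only on a set of measure zero. \hfill$\Box$

\end{document}
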